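\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{fullpage}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\oo{\mathfrak{o}}
\def\OO{\mathfrak{O}}
\def\h{\mathfrak{h}}
\def\bH{\mathbf{H}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

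\title{Anosov groups that are not linear over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Anosov representations are stable under deformation, so their entries can always be specialized to algebraic numbers, and every Anosov group is linear over $\Q$. We show that the integral counterpart fails. For each $N\geq 2$ we construct a projective Anosov subgroup of $\SL_{64}(\Z[1/N])$ which, as an abstract group, is linear over a domain if and only if the domain has characteristic $0$ and $N$ is a unit in it. Thus every finite set of primes occurs as the set of unavoidable denominators of an Anosov group. As an application, we obtain Anosov groups that embed in no lattice of any semisimple real Lie group.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\emph{Anosov representations}, introduced by Labourie \cite{La} and developed by Guichard and Wienhard \cite{GW}, extend convex cocompactness to Lie groups of higher rank. They form an open subset of the representation variety, in which the points with real algebraic coordinates are dense. Specializing to such a point and restricting scalars, one sees that every Anosov group is linear over $\Q$, hence over $\Z[1/N]$ for some $N$.

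This argument takes place in a \emph{field} and gives no control on $N$. Two questions remain.
\vskip 1mm

\noindent
(Q1) \emph{Is every Anosov group linear over $\Z$?}

\noindent
(Q2) \emph{Is every Anosov group isomorphic to a subgroup of a lattice in a semisimple real Lie group?}
\vskip 1mm

\noindent
The main sources of examples suggest positive answers. Cubulated hyperbolic groups admit Anosov representations \cite{DFWZ}, and they are linear over $\Z$ \cite{Ag,HW}. Cocompact lattices in $\Sp(n,1)$, $n\geq2$, which are not cubulated, are arithmetic \cite{Co,GS}. A convex cocompact subgroup of ${\rm PSL}_2(\C)$ can even be moved into a cocompact lattice by an arbitrarily small deformation \cite{Br}. We know of no earlier answer to either question.

We answer both in the negative. Theorem \ref{thm:main} deals with (Q1), and determines all the domains over which our examples are linear. Corollary \ref{cor:lattice} deals with (Q2).

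\subsection{Fixed denominators}
Denote the singular values of a real matrix by $\sigma_1\geq\sigma_2\geq\cdots$.

\begin{defn}\label{def:anosov}
Let $G$ be a finitely generated group with word length $|\cdot|$. A representation $\rho:G\to\GL_d(\R)$ is \emph{projective Anosov} if there is $c>0$ such that
\[
\sigma_1(\rho(w))/\sigma_2(\rho(w))\geq c\,e^{c|w|}\qquad\text{for all } w\in G .
\]
An \emph{Anosov group} is a group with a faithful projective Anosov representation.
\end{defn}

By \cite{KLP,BPS}, this inequality forces $G$ to be word hyperbolic, and it is equivalent to the original definition. It clearly implies that $\ker\rho$ is finite.

A group is \emph{linear over} a domain $\mathcal R$ if it embeds in $\GL_m(\mathcal R)$ for some $m$. Call a prime $p$ a \emph{fixed denominator} of $G$ if $p$ is a unit in every domain of characteristic $0$ over which $G$ is linear. By the opening argument, an Anosov group has finitely many fixed denominators. Our main result shows that finiteness is the only restriction.

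\begin{thm}\label{thm:main}
For every integer $N\geq2$ there is a torsion-free word hyperbolic group $G_N$ with the following properties.
\vskip 1mm

\noindent
{\rm (a)} $G_N$ has a faithful projective Anosov representation with image in $\SL_{64}(\Z[1/N])$.
\vskip 1mm

\noindent
{\rm (b)} $G_N$ is linear over a domain $\mathcal R$ if and only if $\mathcal R$ has characteristic $0$ and $N\in\mathcal R^\times$.
\end{thm}

In particular $G_N$ is not linear over $\Z$, over the ring of all algebraic integers, or over $\Z[x_1,\dots,x_r]$. Linearity over a given ring passes to finite extensions, by induction of representations. So the $G_N$, for $N$ squarefree, are pairwise noncommensurable.

\subsection{Lattices and deformations}
The obstruction behind Theorem \ref{thm:main}(b) is visible on traces. This has two consequences.

\begin{cor}\label{cor:lattice}
The Anosov group $G_N$ is not isomorphic to a subgroup of any lattice in any connected semisimple real Lie group with finite center.
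\end{cor}

\begin{cor}\label{cor:component}
Let $m\geq1$. If a connected component of $\Hom(G_N,\GL_m(\C))$ contains a discrete faithful representation, then it contains no representation whose traces are all algebraic integers.
\end{cor}

The group $G_N$ is an HNN extension of a cocompact lattice $\Gamma\subset\Sp(2,1)$. The stable letter $t$ conjugates an element $a\in\Gamma$ to an element $b\in\Gamma$ with the same eigenvalues. These are chosen so that $a$ is much closer to the identity than $b$ in the $p$-adic topology, for each $p\mid N$. This yields a relation in the Lie algebra,
\[
u\log a=N\,\theta\cdot\log b,\qquad \theta\in\Z[\Gamma],\quad \gcd(u,N)=1 .
\]
Superrigidity carries the relation into every linear representation that is unbounded on $\Gamma$. There it says that $u/N$ is an eigenvalue of the element $\theta t$ of the \emph{integral} group ring.

\begin{rmk}[Earlier work]\label{rmk:earlier}
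(a) M. Kapovich \cite{Ka} used superrigidity in $\Sp(n,1)$ to construct nonlinear hyperbolic groups. Canary, Stover and Tsouvkas \cite{CST} obtained simpler ones by gluing lattices along elements of \emph{different} translation lengths. Their argument is the closest precursor of Section \ref{sec:eigen}. In our groups the lengths agree, and only the $p$-adic depths differ.
\vskip 1mm

\noindent
(b) Linearity of suitable amalgams of hyperbolic groups along cyclic subgroups is due to Tholozan and Tsouvkas \cite{TT}. Anosov representations of such amalgams were constructed by Douba and Tsouvkas \cite{DT} and by Dey and Tsouvkas \cite{DeT}. The examples of \cite{DT} have no discrete embedding in a Lie group of rank one. We need to control denominators and to keep our choice of $a$ and $b$, so we give a direct construction. It uses three known devices: twisting the stable letter by the centralizer of the edge group, placing the pieces in orthogonal directions as in \cite{BC}, and widening collars by passing to congruence subgroups.
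\end{rmk}

Section \ref{sec:setup} defines the groups, states three propositions and deduces Theorem \ref{thm:main} from them. The propositions are proved in Sections \ref{sec:arith}, \ref{sec:eigen} and \ref{sec:anosov}. The corollaries are proved in Section \ref{sec:cor}.

\section{The groups, and reduction of the main theorem}\label{sec:setup}

\subsection{Preliminaries}

\subsubsection{The lattice}\label{sssec:lattice}
Let $k=\Q(\sqrt2)\subset\R$ and $\oo=\Z[\sqrt2]$. The \emph{second embedding} of $k$ is the one sending $\sqrt2$ to $-\sqrt2$. Let $D=(-1,-1)_k$ be the Hamilton quaternion algebra over $k$, with the order $\OO=\oo+\oo i+\oo j+\oo ij$. On the right $D$-module $D^3$, with basis $e_1,e_2,e_3$, consider the Hermitian form
\[
\psi(x,y)=\bar x_1y_1+\bar x_2y_2-\sqrt2\,\bar x_3y_3 .
\]
Its unitary group $\bH$ is a simply connected, absolutely almost simple $k$-group of type $C_3$. We have $H:=\bH(\R)=\Sp(2,1)$, and $\bH$ is compact at the second embedding. Hence
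\[
\Gamma(1)=\bH(k)\cap\GL_3(\OO)
\]
is a cocompact lattice in $H$. Let $\Gamma(n)$ be its subgroup of matrices $\equiv1 \pmod n$. It is Zariski-dense in $\bH$, and torsion-free for $n\geq3$. Let $\h\subset M_3(D)$ be the Lie algebra of $\bH$, and $\h_\oo=\h\cap M_3(\OO)$.

The group $H$ acts on the quaternionic hyperbolic plane. We normalize the distance $d$ so that the curvature lies in $[-4,-1]$, and take $o=[e_3]$ as base point. Define $X\in\h_\oo$ by
\[
Xe_1=0,\qquad Xe_2=e_3,\qquad Xe_3=\sqrt2\,e_2 .
\]
With $\alpha=2^{1/4}$, the eigenvalues of $X$ are $0,\pm\alpha$. The one-parameter group $a_s=\exp(sX/\alpha)$ translates the geodesic $\ell=\{a_so\mid s\in\R\}$ at unit speed.

\subsubsection{Results used}\label{sssec:used}
Let $\Gamma$ be a lattice in $H$. We use the following theorems.
\vskip 1mm

\noindent
(S1) \emph{Archimedean superrigidity} (\cite{Co}, in the form of \cite[Theorem 3.7]{FH}; see also \cite{CST}). For every $\rho:\Gamma\to\GL_d(\R)$ there are a continuous representation $\hat\rho:H\to\GL_d(\R)$ and a representation $\rho_0:\Gamma\to\GL_d(\R)$ with relatively compact image, such that the images of $\hat\rho$ and $\rho_0$ commute and $\rho(\gamma)=\hat\rho(\gamma)\rho_0(\gamma)$ for all $\gamma\in\Gamma$.
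\vskip 1mm

\noindent
(S2) \emph{Non-archimedean superrigidity} \cite{GS}. In every representation of $\Gamma$ over a non-archimedean local field, all eigenvalues of all elements have absolute value $1$.
\vskip 1mm

\noindent
(SA) \emph{Strong approximation} \cite[Theorem 7.12]{PR}. The group $\bH(k)$ is dense in the group of finite adelic points of $\bH$.
\vskip 1mm

\noindent
(Ch) \emph{Chevalley's theorem} \cite{Ch}. Let $U$ be a group of units of a number field, $U'\subset U$ a subgroup of finite index, and $N\geq1$. There is an integer $n_1$ prime to $N$ such that $U'$ contains every $\varepsilon\in U$ with $\varepsilon\equiv1\pmod{n_1}$.
\vskip 1mm

\noindent
(Ti) \emph{Tits' lemma} \cite[Lemma 4.1]{Ti}. If $F$ is a finitely generated field and $\lambda\in F^\times$ has infinite order, then $F$ embeds in a local field in such a way that $|\lambda|\neq1$.

\subsection{The HNN extensions}

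\begin{defn}\label{def:datum}
A \emph{gluing datum} is a triple $(n,g,a)$, where $n\geq3$, $g\in\bH(k)$ and $a=a_\lambda$ with $\lambda>0$, such that both $a$ and $b:=gag^{-1}$ lie in $\Gamma:=\Gamma(n)$. Its group is
\[
G=\langle\,\Gamma,t\mid tat^{-1}=b\,\rangle .
\]
\end{defn}

The group $G$ is finitely generated and torsion-free. Set $Y=\Ad(g)X$, and let $\Z[\Gamma]$ act on $\h$ through $\Ad$. For a real number $\Delta>0$ and an integer $N\geq2$, consider two conditions on the datum. The first is geometric and the second arithmetic.
\vskip 1.5mm

\noindent
$({\rm Sep})_\Delta$\quad We have $d(\ell,\gamma g\ell)\geq\Delta$ for all $\gamma\in\Gamma$. Moreover $d(\ell,\gamma\ell)\geq\Delta$ for $\gamma\in\Gamma\setminus\langle a\rangle$, and $d(g\ell,\gamma g\ell)\geq\Delta$ for $\gamma\in\Gamma\setminus\langle b\rangle$.
\vskip 1.5mm

\noindent
$({\rm Div})_N$\quad There are $\theta\in\Z[\Gamma]$ and an integer $u$ prime to $N$ such that $uX=N\,\theta\cdot Y$.
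\vskip 1.5mm

If $n_0$ is prime to $N$, we say that the datum is \emph{of level $n_0$ away from $N$} if $n_0\mid n$, $g\in\GL_3(\OO[1/N])$ and $g\equiv1\pmod{n_0}$.

\subsection{Three propositions}

\begin{prop}\label{prop:exist}
Let $N\geq2$ and $\Delta>0$, and let $n_0\geq1$ be prime to $N$. There is a gluing datum of level $n_0$ away from $N$ that satisfies $({\rm Sep})_\Delta$ and $({\rm Div})_N$.
\end{prop}

\begin{prop}\label{prop:eigen}
Assume $({\rm Div})_N$. Let $\rho:G\to\GL_m(\C)$ be a representation such that $\rho(\Gamma)$ is unbounded, and let $G$ act on $M_m(\C)$ by conjugation through $\rho$. Then $u/N$ is an eigenvalue of $\theta t\in\Z[G]$ on $M_m(\C)$.
\end{prop}

\begin{prop}\label{prop:anosov}
There is $\Delta>0$, and for each $N\geq2$ an integer $n_0$ prime to $N$, with the following property. If a gluing datum is of level $n_0$ away from $N$ and satisfies $({\rm Sep})_\Delta$, then its group has a projective Anosov representation with image in $\SL_{64}(\Z[1/N])$.
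\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming the three propositions]
Take $\Delta$ and $n_0$ from Proposition \ref{prop:anosov}, and let $G_N$ be the group of a datum given by Proposition \ref{prop:exist}. Its Anosov representation has finite kernel, so it is faithful. This proves (a), the hyperbolicity of $G_N$, and the ``if'' part of (b).

Conversely, let $\rho:G_N\to\GL_m(\mathcal R)$ be faithful. We may assume that $\mathcal R$ is finitely generated. Let $F$ be the field generated by $\mathcal R$ and the eigenvalues of $\rho(a)$. We claim that $F$ has an embedding in $\C$ for which $\rho(\Gamma)$ is unbounded.

If some eigenvalue of $\rho(a)$ has infinite order, apply (Ti) to it. By (S2), the local field obtained is archimedean, and the claim follows. Otherwise, a nontrivial power of $\rho(a)$ is unipotent and of infinite order. Then $F$ has characteristic $0$, and any embedding in $\C$ will do.

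Thus $\mathcal R\subset\C$. The element $\theta t$ acts on the free module $M_m(\mathcal R)$. By Proposition \ref{prop:eigen}, $u/N$ is a root of its characteristic polynomial, which is monic of degree $m^2$ over $\mathcal R$. Clearing denominators gives $u^{m^2}\in N\mathcal R$. As $u$ is prime to $N$, we conclude that $N\in\mathcal R^\times$.
\end{proof}

\section{Construction of the datum: proof of Proposition \ref{prop:exist}}\label{sec:arith}

We first choose $g$, and then the level $n$. For a finite place $v$ of $k$, set
\[
K_v=\bH(k_v)\cap\GL_3(\OO\otimes_\oo\oo_v),\qquad \h_v=\h\otimes_kk_v,\qquad \mathfrak l_v=\h_\oo\otimes_\oo\oo_v .
\]

\subsection{Preliminary lemmas}

\begin{lem}\label{lem:local}
Let $p\mid N$ and $v\mid p$. There is a nonempty open set $\Omega_v\subset\bH(k_v)$, stable under left multiplication by $K_v$, such that for every $x\in\Omega_v$ the $\Z_p$-span of
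\[
\{(\Ad(\kappa)-1)\Ad(x)X\mid\kappa\in K_v\}
\]
contains $N^{-1}\mathfrak l_v$.
\end{lem}

\begin{proof}
Let $\mathcal A\subset\End_{\oo_v}(\mathfrak l_v)$ be the $\Z_p$-span of the operators $\Ad(\kappa)-1$, $\kappa\in K_v$. It is closed under multiplication. The $\Q_p$-space $\Q_p\mathcal A$ is closed, so for each $Z\in\h_v$ it contains
\[
\ad(Z)=\lim_{r\to\infty}p^{-r}\bigl(\Ad(\exp p^rZ)-1\bigr).
\]
Hence it contains the associative $k_v$-algebra generated by $\ad(\h_v)$. Since $\h_v$ is absolutely simple, this algebra is $\End_{k_v}(\h_v)$, by Burnside's theorem. Therefore $\mathcal A\supset p^c\End_{\oo_v}(\mathfrak l_v)$ for some $c\geq0$.

Let $\Omega_v$ be the set of $x$ with $\Ad(x)X\notin p^{-c}N^{-1}\mathfrak l_v$. It is open and $K_v$-stable, and for $x\in\Omega_v$ we have $\mathcal A\cdot\Ad(x)X\supset N^{-1}\mathfrak l_v$.

If $\Omega_v$ were empty, the orbit of $X$ would be bounded. This orbit spans $\h_v$, so $\Ad\bH(k_v)$ would be bounded. But $\bH$ is isotropic over $k_v$, because the quadratic form $\psi(x,x)$ has $12$ variables.
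\end{proof}

For $x\in H$ set $F(x)=\re\tr\bigl(X\cdot\Ad(x)X\bigr)$. This function is invariant under left and right multiplication by the $a_s$. If $d(\ell,x\ell)<\Delta$, then
\begin{equation}\label{eq:near}
x=a_s\,y\,a_{s'}\qquad\text{with } d(o,yo)<\Delta .
\end{equation}
So there is a constant $C_\Delta$ such that $|F(x)|\leq C_\Delta$ whenever $d(\ell,x\ell)<\Delta$.

\begin{lem}\label{lem:g}
There is $g\in\bH(k)\cap\GL_3(\OO[1/N])$ such that $g\equiv1\pmod{n_0}$, $g\in\Omega_v$ for all $v\mid N$, and $|F(g)|>C_\Delta$.
\end{lem}

\begin{proof}
By (SA), some $g_0$ satisfies all conditions except perhaps the last. So does $\gamma g_0$ for every $\gamma\in\Gamma(n_0)$.

The regular function $x\mapsto F(xg_0)$ on $\bH$ is nonconstant, because the vectors $(\Ad(x)-1)\Ad(g_0)X$ span a nonzero invariant subspace, hence all of $\h$. By Zariski density it takes infinitely many values on $\Gamma(n_0)$. These values lie in a fixed fractional ideal of $k$ and are bounded at the second embedding. So they are unbounded in $\R$.
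\end{proof}

Fix such an element $g$ from now on.

\subsection{Choice of the level}
We repeatedly use the following observation. Fix a finitely generated $\oo$-submodule $\mathcal L$ of a $k$-vector space, and a bound.
\vskip 1mm

\noindent
$(*)$ \emph{For $n$ large enough, $0$ is the only element of $n\mathcal L$ that satisfies the bound at both real embeddings.}
\vskip 1mm

\noindent
In all applications below, the bound at the second embedding comes from the compactness of $\bH$ there.

Let $\mathbf A\subset\bH$ be the torus of elements that fix $e_1$ and act on $e_2D\oplus e_3D$ as $\xi+\eta X$, where $\xi^2-\sqrt2\eta^2=1$. Through the eigenvalue $\xi+\eta\alpha$, we identify $\mathbf A(k)$ with the group of elements of $k(\alpha)$ of norm $1$ over $k$. Its positive elements are of the form $a_s$.

Let $U\subset\mathbf A(k)$ be the subgroup of units. It has rank $1$ by Dirichlet's theorem. Let $U'$ be the group of positive elements of $U$ that lie in $\Gamma(1)\cap g^{-1}\Gamma(1)g$. It contains all positive elements of $U$ that are congruent to $1$ modulo a suitable integer, so it has finite index in $U$.

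\begin{claim}\label{cl:mixed}
For $n$ large enough, $d(\ell,\gamma g\ell)\geq\Delta$ for all $\gamma\in\Gamma(n)$.
\end{claim}

\begin{proof}
Otherwise $|F(\gamma g)|\leq C_\Delta<|F(g)|$. Then $F(\gamma g)-F(g)$ is nonzero, is bounded independently of $n$, and lies in $n$ times a fixed fractional ideal. This contradicts $(*)$.
\end{proof}

\begin{claim}\label{cl:same}
For $n$ large enough, if $x\in\{1,g\}$, $\gamma\in\Gamma(n)$ and $d(x\ell,\gamma x\ell)<\Delta$, then $x^{-1}\gamma x\in\mathbf A(k)$.
\end{claim}

\begin{proof}
Set $Z=\Ad(x)X$. Fix a nontrivial $\delta\in xU'x^{-1}\subset\Gamma(1)$; it fixes $Z$. By \eqref{eq:near} applied to $x^{-1}\gamma x$, there is $r\in\Z$ such that $\Ad(\delta^r\gamma)Z$ lies in a bounded set independent of $n$ and $\gamma$. The difference
\[
\Ad(\delta^r\gamma)Z-Z=\Ad(\delta^r)\bigl(\Ad(\gamma)Z-Z\bigr)
\]
lies in $n$ times a fixed multiple of $\h_\oo$. By $(*)$ it vanishes. Thus $x^{-1}\gamma x$ centralizes $X$, that is,
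\[
x^{-1}\gamma x=\diag(q_1,q_2,q_2)\,a_s\qquad\text{with } q_1,q_2\in\HH,\ |q_1|=|q_2|=1 .
\]
Apply $(*)$ to the bounded vector $\gamma xe_1-xe_1$. This gives $q_1=1$. Apply it next to $\Ad(\gamma)Z'-Z'$, for $Z'=\Ad(x)\diag(0,q,q)$ and $q\in\{i,j\}$. These vectors are bounded because $a_s$ commutes with $\diag(0,q,q)$. So $q_2$ commutes with $i$ and $j$, and $q_2=\pm1$.
\end{proof}

Let $n_1$ be given by (Ch) for $U'\subset U$. Choose a multiple $n\geq3$ of $n_0n_1$ which is prime to $N$ and large enough for both claims. Set $\Gamma=\Gamma(n)$.

\begin{claim}\label{cl:edge}
The groups $\mathbf A(k)\cap\Gamma$ and $\mathbf A(k)\cap g^{-1}\Gamma g$ are equal, and are generated by some $a=a_\lambda$ with $\lambda>0$.
\end{claim}

\begin{proof}
An element $\varepsilon$ of either group is an eigenvalue of a matrix in $\Gamma(n)$. So it is a unit congruent to $1$ modulo $n$, and it lies in $U'$. For $\varepsilon\in U'$, both matrices $\varepsilon$ and $g\varepsilon g^{-1}$ lie in $\Gamma(1)$. As $g\in\GL_3(\OO[1/N])$ and $n$ is prime to $N$, one of them is congruent to $1$ modulo $n$ if and only if the other is. Hence the two groups coincide. They have finite index in $U'$, which is infinite cyclic.
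\end{proof}

\subsection{End of the proof}
By Claim \ref{cl:edge}, $(n,g,a)$ is a gluing datum, and it is of level $n_0$ away from $N$. The three claims give $({\rm Sep})_\Delta$.

It remains to check $({\rm Div})_N$. The module $\mathcal M=\Z[\Gamma]\cdot Y$ is finitely generated over $\Z$, as it lies in a rational multiple of $\h_\oo$. Let $p\mid N$. Since $p\nmid n$, (SA) shows that $\Gamma$ is dense in $\prod_{v\mid p}K_v$. Hence the closed submodule $\mathcal M\otimes\Z_p$ of $\bigoplus_{v\mid p}\h_v$ is stable under each $K_v$.

For $\kappa\in K_v$, the vector $(\Ad(\kappa)-1)Y$ has zero component at the other places. By Lemma \ref{lem:local}, $\mathcal M\otimes\Z_p$ contains $\bigoplus_{v\mid p}N^{-1}\mathfrak l_v$, and so contains $X/N$. This holds for every $p\mid N$. Therefore the class of $X/N$ modulo $\mathcal M$ has finite order $u$ prime to $N$. This is $({\rm Div})_N$. \qed

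\section{The forced eigenvalue: proof of Proposition \ref{prop:eigen}}\label{sec:eigen}

For $P\in\GL_m(\C)$, let $L(P)\in M_m(\C)$ be the matrix that acts as the scalar $\log|\zeta|$ on the generalized $\zeta$-eigenspace of $P$, for each eigenvalue $\zeta$. The map $L$ commutes with conjugation.

View $\C^m$ as a real vector space, and write $\rho|_\Gamma=\hat\rho\,\rho_0$ as in (S1). Let
\[
\phi=d\hat\rho:\h\otimes_k\R\longrightarrow\End_\R(\C^m).
\]
Since $\rho_0(\Gamma)$ commutes with $\hat\rho(H)$, we have
\begin{equation}\label{eq:equiv}
\phi(\Ad(\gamma)Z)=\rho(\gamma)\,\phi(Z)\,\rho(\gamma)^{-1}\qquad(\gamma\in\Gamma,\ Z\in\h\otimes_k\R).
\end{equation}

The operator $\phi(X)$ is diagonalizable with real eigenvalues. We have $\rho(a)=\exp\bigl(\frac\lambda\alpha\phi(X)\bigr)\rho_0(a)$, where the second factor commutes with $\phi(X)$ and lies in a compact group. The same applies to $b=\exp(\frac\lambda\alpha Y)$. Hence
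\begin{equation}\label{eq:log}
L(\rho(a))=\tfrac\lambda\alpha\,\phi(X),\qquad L(\rho(b))=\tfrac\lambda\alpha\,\phi(Y).
\end{equation}
In particular $\phi(X)$ and $\phi(Y)$ belong to $M_m(\C)$. The relation $tat^{-1}=b$ now gives
\[
\phi(Y)=\rho(t)\,\phi(X)\,\rho(t)^{-1}=t\cdot\phi(X).
\]
Apply $\phi$ to $({\rm Div})_N$ and use \eqref{eq:equiv}. We obtain
\[
u\,\phi(X)=N\,\theta\cdot\phi(Y)=N\,(\theta t)\cdot\phi(X).
\]

Finally, $\phi(X)\neq0$. Otherwise $\phi$ would vanish, as $\h\otimes_k\R$ is simple. Then $\hat\rho$ would be trivial and $\rho(\Gamma)=\rho_0(\Gamma)$ would be bounded. So $\phi(X)$ is an eigenvector of $\theta t$ with eigenvalue $u/N$. \qed

\section{The Anosov representation: proof of Proposition \ref{prop:anosov}}\label{sec:anosov}

\subsection{Setup of the proof}
For $x,y\in D^3$, let $xy^*$ be the endomorphism $v\mapsto x\,\psi(y,v)$ of $D^3$. We use three $\bH$-modules over $k$, each with an invariant symmetric bilinear form $\langle\,,\rangle$.
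\vskip 1mm

\noindent
(i) $S$ is the space of $\psi$-self-adjoint endomorphisms of $D^3$, with $\langle P,P'\rangle=\re\tr(PP')$. It has dimension $15$, and $\langle xx^*,yy^*\rangle=|\psi(x,y)|^2$. The eigenvalues of $X$ on $S$ are $\pm2\alpha$, $\pm\alpha$ and $0$, with multiplicities $1$, $4$ and $5$. This gives an orthogonal decomposition
\[
S=S_2\oplus S_1\oplus S_0,\qquad S_r=\ker(X^2-r^2\sqrt2).
\]

\noindent
(ii) $W=D^3$, with the form $2\re\psi$. It has dimension $12$. Set $\Pi=e_2D\oplus e_3D$.
\vskip 1mm

\noindent
(iii) $T$ is a copy of the quadratic space $S_0$, with trivial action of $\bH$.
\vskip 1mm

Let $\tau$ be the representation of $\bH$ on the orthogonal sum $V=S\oplus W\oplus T$, of dimension $32$. The form on $V$ is positive definite at the second embedding.

The map $\pi\mapsto\pi e_1^*+e_1\pi^*$ is an isometry $\Pi\to S_1$ that commutes with $X$. Let $z\in\GL(V)$ be the involution that exchanges $S_1$ with $\Pi$ through this map, exchanges $S_0$ with $T$, and fixes $S_2$ and $e_1D$ pointwise. Then $z$ is an isometry defined over $k$, and it commutes with all $\tau(a_s)$.

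For any gluing datum, the formulas
\begin{equation}\label{eq:rho}
\rho|_\Gamma=\tau|_\Gamma,\qquad\rho(t)=\tau(g)z
\end{equation}
therefore define a representation $\rho$ of $G$ by isometries of $V$.

\subsection{Products of matrices}\label{ssec:products}
We now work over $\R$, with a fixed Euclidean norm on $V\otimes_k\R$. In this subsection, constants depend only on $\tau$, $z$ and this norm, and not on the gluing datum.

Let $f=e_3/\alpha$, so that $\psi(f,f)=-1$. The unit tangent vectors at $o$ are the unit vectors $\omega=e_1\omega_1+e_2\omega_2$, with corresponding geodesics $s\mapsto[f\cosh s+\omega\sinh s]$. The direction of $\ell$ is $e_2$, and $\omega$ is perpendicular to $\ell$ if and only if $\re\omega_2=0$. Set
\[
E(\omega)=(f+\omega)(f+\omega)^*\in S\otimes_k\R,\qquad E_\pm=E(\pm e_2),\qquad\mathcal U=\{E(\omega)\mid\re\omega_2=0\}.
\]
The $E(\omega)$ form a compact set of nonzero vectors. The vectors $E_\pm$ span $S_2\otimes_k\R$, and
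\[
\tau(a_s)E_\pm=e^{\pm2s}E_\pm,\qquad\langle E_+,E_-\rangle=4,\qquad\langle E_\pm,E_\pm\rangle=0 .
\]

Let $y\in H$ with $r=d(o,yo)>0$. Put $E^+(y)=E(\omega)$, where $\omega$ is the initial direction of the segment $[o,yo]$, and $E^-(y)=E^+(y^{-1})$. The eigenvalue $e^{2r}$ of $\tau(a_r)$ is simple, and all others are at most $e^r$. The Cartan decomposition of $y$ thus gives
\begin{equation}\label{eq:cartan}
\tau(y)\xi=e^{2r}\Bigl(\tfrac14\langle E^-(y),\xi\rangle\,E^+(y)+O(e^{-r}\|\xi\|)\Bigr),\qquad\|{\textstyle\bigwedge^2}\tau(y)\|=O(e^{3r}).
\end{equation}
For $\mu\in\R$ set $B(\mu)=\tau(a_\mu)z$. Then $\|B(\mu)\|=O(e^{2|\mu|})$ and $\|\bigwedge^2B(\mu)\|=O(e^{3|\mu|})$.

The involution $z$ was designed for the next lemma.

\begin{lem}\label{lem:transverse}
For $E,E'\in\mathcal U$ and $\mu\in\R$, we have $\langle E',B(\mu)E\rangle\geq\frac14e^{2|\mu|}$.
\end{lem}

\begin{proof}
If $\re\omega_2=0$, then $\langle E(\omega),E_\pm\rangle=|-1\pm\omega_2|^2=1+|\omega_2|^2\geq1$. So the component of $E$ in $S_2$ is $c\,(E_++E_-)$ with $c\geq\frac14$. The involution $z$ fixes this component. It sends the other components of $E$ into $W\oplus T$, which is stable under $\tau(a_\mu)$ and orthogonal to $E'$. Therefore
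\[
\langle E',B(\mu)E\rangle=c\bigl(e^{2\mu}\langle E',E_+\rangle+e^{-2\mu}\langle E',E_-\rangle\bigr)\geq\tfrac14e^{2|\mu|}.\qedhere
\]
\end{proof}

The following is an instance of the familiar ``avalanche principle'' for products of almost rank one matrices.

\begin{lem}\label{lem:product}
There are $\Delta\geq1$ and $c>0$ with the following property. Let $y_0,\dots,y_\nu\in H$ satisfy $r_i:=d(o,y_io)\geq\Delta$, and assume that $E^-(y_{i-1}),E^+(y_i)\in\mathcal U$ for $1\leq i\leq\nu$. Then, for all $\mu_1,\dots,\mu_\nu\in\R$, the product
\[
P=\tau(y_0)\,B(\mu_1)\,\tau(y_1)\cdots B(\mu_\nu)\,\tau(y_\nu)
\]
satisfies $\sigma_1(P)/\sigma_2(P)\geq c\,e^{\Sigma/2}$, where $\Sigma=\sum r_i+\sum|\mu_i|$.
\end{lem}

\begin{proof}
Choose $\epsilon>0$ smaller than $\frac12\min_\omega\|E(\omega)\|$ and such that $|\langle E',B(\mu)\eta\rangle|\leq\frac18e^{2|\mu|}$ for all $E'\in\mathcal U$, $\mu\in\R$ and $\|\eta\|\leq\epsilon$.

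Let $\xi=E^+(y_i)+\eta$, with $i\geq1$ and $\|\eta\|\leq\epsilon$. By Lemma \ref{lem:transverse},
\[
\beta:=\langle E^-(y_{i-1}),B(\mu_i)\xi\rangle\geq\tfrac18e^{2|\mu_i|},\qquad\text{while}\quad\|B(\mu_i)\xi\|=O(e^{2|\mu_i|}).
\]
By \eqref{eq:cartan},
\[
\tau(y_{i-1})B(\mu_i)\xi=\tfrac14e^{2r_{i-1}}\beta\,\bigl(E^+(y_{i-1})+\eta'\bigr),\qquad\|\eta'\|=O(e^{-\Delta}).
\]
For $\Delta$ large we have $\|\eta'\|\leq\epsilon$, so this step can be iterated.

To start, take a vector $\xi_0$ of bounded norm with $\langle E^-(y_\nu),\xi_0\rangle=4$. Then $\tau(y_\nu)\xi_0=e^{2r_\nu}(E^+(y_\nu)+\eta)$ with $\|\eta\|\leq\epsilon$, again for $\Delta$ large. After $\nu$ steps we get
\[
\sigma_1(P)\geq c_1\,32^{-\nu}e^{2\Sigma}
\]
for a constant $c_1>0$. On the other hand, $\sigma_1(P)\sigma_2(P)=\|\bigwedge^2P\|\leq C^{2\nu+1}e^{3\Sigma}$ for a constant $C\geq1$. Hence
\[
\sigma_1(P)/\sigma_2(P)\geq c_1^2\,(32C)^{-2(\nu+1)}e^{\Sigma}.
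\]
As $\Sigma\geq(\nu+1)\Delta$, it suffices to require also that $e^{\Delta/2}\geq(32C)^2$.
\end{proof}

\subsection{The singular value gap}
Fix $\Delta$ as in Lemma \ref{lem:product}.

\begin{lem}\label{lem:gap}
If the datum satisfies $({\rm Sep})_\Delta$, then the representation \eqref{eq:rho} on $V\otimes_k\R$ is projective Anosov.
\end{lem}

\begin{proof}
Constants may now depend on the datum. Since $\Gamma$ is cocompact, its word length is bounded by an affine function of $d(o,\gamma o)$. Together with the Cartan decomposition, this gives the required inequality for elements of $\Gamma$.

Let $w\in G\setminus\Gamma$, with reduced expression
\[
w=\gamma_0t^{\varepsilon_1}\gamma_1\cdots t^{\varepsilon_\nu}\gamma_\nu\qquad(\nu\geq1,\ \gamma_i\in\Gamma,\ \varepsilon_i=\pm1).
\]
Thus no subword is of the form $t\gamma t^{-1}$ with $\gamma\in\langle a\rangle$, or $t^{-1}\gamma t$ with $\gamma\in\langle b\rangle$. Since $\rho(t)=\tau(g)z$ and $\rho(t^{-1})=z\tau(g^{-1})$, we have
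\[
\rho(w)=\tau(x_0)\,z\,\tau(x_1)\,z\cdots z\,\tau(x_\nu).
\]
Here $x_i$ is $\gamma_i$, multiplied on the left by $g^{-1}$ if $\varepsilon_i=-1$, and on the right by $g$ if $\varepsilon_{i+1}=1$.
\vskip 1mm

\noindent
{\bf Step 1: decomposition of the $x_i$.} For $0<i<\nu$, the element $x_i$ has one of the forms
\[
\gamma g,\qquad g^{-1}\gamma,\qquad\gamma\ \text{ with }\gamma\notin\langle a\rangle,\qquad g^{-1}\gamma g\ \text{ with }\gamma\notin\langle b\rangle .
\]
In each case $({\rm Sep})_\Delta$ gives $r_i:=d(\ell,x_i\ell)\geq\Delta$. The geodesics $\ell$ and $x_i\ell$ have a common perpendicular. Translating its feet along the two geodesics, we write
\[
x_i=a_{s_i}\,y_i\,a_{s_i'},\qquad d(o,y_io)=r_i,\qquad E^\pm(y_i)\in\mathcal U .
\]
At the two ends, project $x_0^{-1}o$ and $x_\nu o$ orthogonally to $\ell$. This gives $x_0=y_0a_{s_0'}$ and $x_\nu=a_{s_\nu}y_\nu$, where $E^-(y_0)\in\mathcal U$ unless $y_0o=o$, and $E^+(y_\nu)\in\mathcal U$ unless $y_\nu o=o$. Set $\mu_i=s'_{i-1}+s_i$ for $1\leq i\leq\nu$. As $z$ commutes with the $\tau(a_s)$,
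\[
\rho(w)=\tau(y_0)\,B(\mu_1)\,\tau(y_1)\cdots B(\mu_\nu)\,\tau(y_\nu).
\]

\noindent
{\bf Step 2: the gap.} Set $r_i=\max(\Delta,d(o,y_io))$ for $i\in\{0,\nu\}$. If $d(o,y_0o)<\Delta$, replace $y_0$ in the last product by the transvection of length $\Delta$ through $o$ in the direction $e_1$. Do the same for $y_\nu$. This changes the singular values by bounded factors, and Lemma \ref{lem:product} now applies. We get
\begin{equation}\label{eq:gap}
\sigma_1(\rho(w))/\sigma_2(\rho(w))\geq c'e^{\Sigma/2},\qquad\Sigma=\sum_{i=0}^\nu r_i+\sum_{i=1}^\nu|\mu_i| .
\end{equation}

\noindent
{\bf Step 3: the word length.} The relations $t=b^{-q}ta^q$ and $t^{-1}=a^{-q}t^{-1}b^q$, for $q\in\Z$, allow us to replace $(x_{i-1},x_i)$ by $(x_{i-1}a^{-q},a^qx_i)$. This changes neither $w$, nor the $y_i$, nor the $\mu_i$. So we may assume that $|s_i'|\leq\lambda$ for all $i<\nu$. With $\mu_0=0$, we then have
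\[
d(o,x_io)\leq|\mu_i|+r_i+2\lambda\qquad(0\leq i\leq\nu).
\]
Since $r_i\geq1$, the word length of $\gamma_i$ is $O(|\mu_i|+r_i)$, and $\nu\leq\Sigma$. Hence $|w|=O(\Sigma)$. With \eqref{eq:gap}, this proves the lemma.
\end{proof}

\subsection{End of the proof}
View $V$ as a $\Q$-vector space of dimension $64$. The resulting real representation of $G$ is $\rho\oplus\rho'$, where $\rho'$ comes from the second embedding. The representation $\rho'$ preserves a positive definite form, so it is bounded.

As $\det\rho=\pm1$, we have $\sigma_1(\rho(w))^{32}\geq\bigl(\sigma_1(\rho(w))/\sigma_2(\rho(w))\bigr)^{31}$. So $\sigma_1(\rho(w))$ itself grows exponentially with $|w|$, and $\rho\oplus\rho'$ is projective Anosov. Its determinant is $N_{k/\Q}(\pm1)=1$.

It remains to bound the denominators. Let $V_\oo\subset V$ be the sum of $S\cap M_3(\OO)$, of $\OO^3$, and of a lattice in $T$. The lattice $\mathcal L=V_\oo+zV_\oo$ is stable under $z$. Choose an integer $c\geq1$ with $c\mathcal L\subset V_\oo$, and let $n_0$ be the largest divisor of $c$ prime to $N$. These choices do not involve the datum.

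If $x\in\bH(k)\cap\GL_3(\OO[1/N])$ and $x\equiv1\pmod{n_0}$, then
\[
(\tau(x)-1)\,\mathcal L[1/N]\subset(\tau(x)-1)\,c^{-1}V_\oo[1/N]\subset V_\oo[1/N]\subset\mathcal L[1/N].
\]
For a datum of level $n_0$ away from $N$, this applies to $g^{\pm1}$ and to all elements of $\Gamma$. Hence $\rho(G)$ preserves $\mathcal L[1/N]$, which is a free $\Z[1/N]$-module of rank $64$. \qed

\section{Proofs of the corollaries}\label{sec:cor}

Both corollaries rest on the following form of Proposition \ref{prop:eigen}. Here $\Gamma$ is the vertex group of $G_N$.

\begin{lem}\label{lem:trace}
If all traces of a representation $\rho:G_N\to\GL_m(\C)$ are algebraic integers, then $\rho(\Gamma)$ is bounded.
\end{lem}

\begin{proof}
The trace of $w\in G_N$ on $M_m(\C)$ is $\tr\rho(w)\cdot\tr\rho(w^{-1})$. So all power sums of the eigenvalues $\zeta_1,\dots,\zeta_{m^2}$ of $\theta t$ are algebraic integers. By Newton's identities, the $\zeta_i$ are algebraic numbers. For every non-archimedean absolute value, the series
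\[
\sum_{r\geq0}\Bigl(\sum_i\zeta_i^r\Bigr)x^r=\sum_i\frac1{1-\zeta_ix}
\]
converges on the open unit disc, so it has no pole there. Hence the $\zeta_i$ are algebraic integers. Since $u/N$ is not one, Proposition \ref{prop:eigen} shows that $\rho(\Gamma)$ is bounded.
\end{proof}

\subsection{Proof of Corollary \ref{cor:lattice}}
Suppose that $G_N$ is contained in a lattice $\Lambda$ of a connected semisimple Lie group $\mathsf L$ with finite center. Divide $\mathsf L$ by its center and its compact factors. The image of $\Lambda$ is a lattice, and the torsion-free group $G_N$ still embeds in it. So we may assume that $\mathsf L$ is a product of noncompact adjoint simple groups.

The group $\Gamma$ is infinite and discrete, so its projection to some factor $\mathsf L_1$ is unbounded. As $\Gamma$ has property (T), it has bounded orbits on real and complex hyperbolic spaces \cite{BHV}. So $\mathsf L_1$ is not locally isomorphic to ${\rm SO}(r,1)$ or ${\rm SU}(r,1)$.

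A subgroup of finite index in $\Lambda$ is a product of irreducible lattices in subproducts of $\mathsf L$. The one whose subproduct contains $\mathsf L_1$ is arithmetic, by \cite{Ma} in higher rank and by \cite{Co,GS} in rank one. In the adjoint representation, the eigenvalues of the elements of an arithmetic lattice are algebraic integers. Every element of $\Lambda$ has a power in the subgroup of finite index above. So the eigenvalues of all elements of $\Lambda$ on the Lie algebra of $\mathsf L_1$ are algebraic integers.

The adjoint action of $G_N$ on this Lie algebra is unbounded on $\Gamma$. This contradicts Lemma \ref{lem:trace}. \qed

\subsection{Proof of Corollary \ref{cor:component}}
The element $X/\alpha$ has eigenvalues $0,\pm1$ in the standard representation of the simply connected group $\Sp_6(\C)$. So it has integer eigenvalues in every finite-dimensional representation of $H$. By \eqref{eq:log}, the spectral radius of $\rho(a)$ belongs to the discrete set $e^{\lambda\Z}$ for every $\rho:G_N\to\GL_m(\C)$. By the argument of Section \ref{sec:eigen}, it equals $1$ exactly when $\rho(\Gamma)$ is bounded.

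The spectral radius is continuous in $\rho$, so it is constant on connected components. On a component that contains a discrete faithful representation, $\rho(\Gamma)$ is therefore always unbounded. Lemma \ref{lem:trace} concludes the proof. \qed

\begin{thebibliography}{DFWZ}

\bibitem[Ag]{Ag} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

\bibitem[BC]{BC} M. Baker and D. Cooper, \emph{A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds}, J. Topol. 1 (2008).

\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem[BPS]{BPS} J. Bochi, R. Potrie and A. Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019).

\bibitem[Br]{Br} R. Brooks, \emph{Circle packings and co-compact extensions of Kleinian groups}, Invent. Math. 86 (1986).

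\bibitem[CST]{CST} R. Canary, M. Stover and K. Tsouvkas, \emph{New nonlinear hyperbolic groups}, Bull. Lond. Math. Soc. 51 (2019).

\bibitem[Ch]{Ch} C. Chevalley, \emph{Deux th\'eor\`emes d'arithm\'etique}, J. Math. Soc. Japan 3 (1951).

\bibitem[Co]{Co} K. Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. 135 (1992).

\bibitem[DeT]{DeT} S. Dey and K. Tsouvkas, \emph{Anosov representations of amalgams}, preprint, 2025.

\bibitem[DFWZ]{DFWZ} S. Douba, B. Fl\'echelles, T. Weisman and F. Zhu, \emph{Cubulated hyperbolic groups admit Anosov representations}, preprint, 2023.

\bibitem[DT]{DT} S. Douba and K. Tsouvkas, \emph{Anosov groups that are indiscrete, superrigid, and undistorted}, preprint, 2022.

\bibitem[FH]{FH} D. Fisher and T. Hitchman, \emph{Strengthening Kazhdan's property (T) by Bochner methods}, Geom. Dedicata 160 (2012).

\bibitem[GS]{GS} M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. Inst. Hautes \'Etudes Sci. 76 (1992).

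\bibitem[GW]{GW} O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).

\bibitem[HW]{HW} F. Haglund and D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem[Ka]{Ka} M. Kapovich, \emph{Representations of polygons of finite groups}, Geom. Topol. 9 (2005).

\bibitem[KLP]{KLP} M. Kapovich, B. Leeb and J. Porti, \emph{A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings}, Geom. Topol. 22 (2018).

\bibitem[La]{La} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).

\bibitem[Ma]{Ma} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[PR]{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[TT]{TT} N. Tholozan and K. Tsouvkas, \emph{Linearity and indiscreteness of amalgamated products of hyperbolic groups}, preprint, 2021.

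\bibitem[Ti]{Ti} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra 20 (1972).

\end{thebibliography}

\end{document}
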